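\documentclass[prl,preprint]{revtex4}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Exact bounds on the energy, Tan's contact, and collective oscillations of strongly interacting Fermi gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two component Fermi gas with zero-range interactions. From an operator inequality for the pair density, we obtain an energy functional that lies below the exact energy of every state. It gives a closed-form lower bound on the equation of state in the BCS-BEC crossover. At unitarity we prove that the Bertsch parameter obeys $1+\beta\geq 0.2067$, where the best earlier rigorous lower bound was zero. On the BCS side we show that our bound is exact to first order in the scattering length $a$, and that the contact density is asymptotic to $4\pi^2n^2a^2$. We also derive two-sided bounds on the contact at every coupling. For a harmonic trap, we bound the energy, the contact, and the monopole frequency at any particle number.
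\end{abstract}

\maketitle

\section{I. Introduction}

Feshbach resonances allow a cold Fermi gas to be tuned from a Bardeen-Cooper-Schrieffer (BCS) superfluid to a Bose-Einstein condensate (BEC) of molecules~\cite{rev}. When the range of the force is negligible, the ground state at density $n=k_F^3/(3\pi^2)$ depends only on $\xi=(k_Fa)^{-1}$, where $a$ is the scattering length. We write the energy per particle as $\epsilon_Fh(\xi)$, with $\epsilon_F$ the Fermi energy. At unitarity $h(0)=3(1+\beta)/5$, which defines the Bertsch parameter $1+\beta$. The slope of $h$ gives Tan's contact density $c=sk_F^4$, which controls the large momentum tails of the momentum distribution and of the structure factor~\cite{tan,wc}.

DelloStritto and De Silva~\cite{dd} calculated the contact and the collective frequencies from a Pad\'e interpolation of $h(\xi)$ and from mean field theory. Neither method controls its error. Much more precise numbers have appeared since. Auxiliary-field Monte Carlo gives $1+\beta=0.372(5)$~\cite{afmc}, and experiment gives $0.376(4)$~\cite{ku}. Fixed-node Monte Carlo gives the variational upper bound $0.383(1)$~\cite{fn} and the estimate $s\approx0.11$ at unitarity~\cite{gsc}. These methods do not provide a proven lower bound on the energy.

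Lower bounds are difficult because the kinetic and interaction energies diverge with opposite signs in the zero-range limit. Moser and Seiringer proved stability for $N+1$ and for $2+2$ fermions~\cite{ms}. The general equal-mass case was settled very recently by Goto~\cite{goto}, who used Lieb's spin-reflection positivity~\cite{lieb89}. For the balanced gas, that work shows that the thermodynamic limit exists and that
\begin{equation}
h(\xi)\geq0\quad(\xi\leq0),\qquad h(\xi)\geq-\xi^2\quad(\xi>0).\label{goto}
\end{equation}
This is sharp in the BEC limit, but it contains no Fermi pressure. It leaves open whether $1+\beta$ is positive, and even whether $h$ tends to the ideal gas value as $a\to0^-$. The first order term of the dilute expansion has been proved for repulsive potentials~\cite{lss}, and a Lieb-Thirring inequality is known for a different model of point interactions~\cite{fs}. Neither result covers the attractive zero-range gas.

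In this paper we prove a lower bound on $h(\xi)$ that retains the Fermi pressure. Our main result is Eq.~(\ref{main}), which gives $1+\beta\geq0.2067$. To our knowledge this is the first proof that the Bertsch parameter is positive. We also prove a matching upper bound in the BCS limit, which determines the leading interaction energy and the contact there.

Section II contains the energy functional and the lower bound. In section III we bound the contact and treat the BCS limit. Sections IV and V concern the trapped gas and its monopole oscillation, and section VI is a summary.

\section{II. The energy functional and the equation of state}

We set $\hbar=2m=1$ and use the standard lattice regularization~\cite{wc}, with spacing $\ell$, in a periodic box of side $L$. We write $\int dx=\ell^3\sum_x$ and $\int_k=L^{-3}\sum_k$, and $\delta_x$ is the function equal to $\ell^{-3}$ at $x$ and zero elsewhere. The operator $\psi_\sigma(f)=\int dx\,\overline{f(x)}\psi_\sigma(x)$ annihilates an atom of spin $\sigma$ in the orbital $f$. Because the atoms are fermions, its operator norm equals the $L^2$ norm $\|f\|$. We put
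\[
B(f)=\psi_\downarrow(f)\psi_\uparrow(f),\qquad B_x=B(\delta_x),
\]
and we let $\Gamma(A)$ denote the one-body operator $A$ summed over all atoms. The Hamiltonian is
\begin{equation}
H=\Gamma(\epsilon)-g\int dx\,B_x^\dagger B_x,\qquad
\frac1g=\int_{\rm BZ}\frac{d^3k}{(2\pi)^3}\frac{1}{2\epsilon_k}-\frac{1}{8\pi a}.\label{ham}
\end{equation}
Here $\epsilon_k=2\ell^{-2}\sum_i(1-\cos k_i\ell)$, so that $4k^2/\pi^2\leq\epsilon_k\leq k^2$ in the Brillouin zone. The coupling $g$ is positive for small $\ell$.

By the ground state of the uniform gas we mean a density matrix that minimizes $\langle H\rangle$ at mean density $n$. The zero-range limit is $L\to\infty$ followed by $\ell\to0$. Every statement about this limit holds for all of its accumulation points.

\subsection{An inequality for the pair density}

Let $A$ be any positive definite, spin independent one-body operator, and let $G_A(x)=\langle\delta_x,A^{-1}\delta_x\rangle$. Fix $x$ and put $f_t=e^{-tA}\delta_x$. Since $f_t\to0$ as $t\to\infty$,
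\[
B_x=-\int_0^\infty dt\,\frac{d}{dt}B(f_t)
=\int_0^\infty dt\,\big[\psi_\downarrow(f_t)\psi_\uparrow(Af_t)-\psi_\uparrow(f_t)\psi_\downarrow(Af_t)\big].
\]
We apply this to an arbitrary vector $\Psi$ and bound the left factor of each product by its operator norm:
\[
\|B_x\Psi\|\leq\sum_\sigma\int_0^\infty dt\,\|f_t\|\,\|\psi_\sigma(Af_t)\Psi\|.
\]
Now $2\int_0^\infty\|f_t\|^2dt=G_A(x)$. The Cauchy-Schwarz inequality in $(\sigma,t)$ therefore gives
\[
\frac{\|B_x\Psi\|^2}{G_A(x)}\leq\sum_\sigma\int_0^\infty dt\,\|\psi_\sigma(Ae^{-tA}\delta_x)\Psi\|^2 .
\]
We sum over $x$, using $\int dx\,|\delta_x\rangle\langle\delta_x|=1$ and $\int_0^\infty A^2e^{-2tA}dt=A/2$. The result is
\begin{equation}
\int dx\,\frac{B_x^\dagger B_x}{G_A(x)}\leq\frac12\,\Gamma(A),\label{pair}
\end{equation}
valid for all numbers of up and down spins. The choice $A=\epsilon+\text{const}$ reproduces Goto's bound, Eq.~(\ref{goto}). Our improvements come from other choices of $A$.

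We will also need a weighted form on the infinite lattice. If $A$ is bounded with a bounded inverse and $\chi(x)>0$ is bounded, then
\begin{equation}
\int dx\,\chi(x)^2\frac{B_x^\dagger B_x}{G_A(x)}\leq\frac12\,\Gamma(\chi A\chi).\label{pairloc}
\end{equation}
For states supported in a finite set $\Lambda$ of sites, this is Eq.~(\ref{pair}) for the operator $\chi A_\Lambda\chi$, where $A_\Lambda$ is the restriction of $A$ to $\Lambda$, combined with $G_{A_\Lambda}\leq G_A$. Such states are dense at each particle number.

Let $n_k$ be the spin averaged momentum distribution of any state in the box. Taking $A_k=(n_k+\eta)^{-1/2}$ in Eq.~(\ref{pair}) and letting $\eta\to0^+$, we obtain the energy functional
\begin{equation}
\frac{\langle H\rangle}{L^3}\geq2\int_k\epsilon_kn_k-g\Big(\int_k\sqrt{n_k}\Big)^2 .\label{func}
\end{equation}
Square roots of occupation numbers are familiar from M\"uller's approximate functional for Coulomb systems~\cite{muller}. For the contact attraction they give an exact inequality.

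\subsection{Lower bound in the crossover}

To exploit the Pauli constraint $n_k\leq1$, we flatten $A$ at low momenta:
\[
A_k=\max(\epsilon_k,q^2)-uq^2,\qquad q>0,\quad u<1 .
\]
Define
\begin{align}
J(u)&=\int_1^\infty\frac{dk}{k^2-u},\nonumber\\
X(u)&=1-uJ(u)-\frac{1}{3(1-u)},\label{XY}\\
Y(u)&=1+\frac32(1-u)+\frac32(1-u)^2J(u).\nonumber
\end{align}
Explicitly, $J=\mathrm{artanh}(\sqrt u)/\sqrt u$ for $u>0$ and $J=\arctan(\sqrt{-u})/\sqrt{-u}$ for $u<0$.

The difference $1/A_k-1/\epsilon_k$ is $O(k^{-2})$ at small $k$ and $O(k^{-4})$ at large $k$, uniformly in $\ell$. By dominated convergence, the zero-range limit gives
\begin{equation}
G_A-\frac2g\;\to\;\frac{1}{4\pi a}+\int\frac{d^3k}{(2\pi)^3}\Big[\frac{1}{\max(k^2,q^2)-uq^2}-\frac{1}{k^2}\Big]
=\frac{1}{4\pi a}-\frac{qX(u)}{2\pi^2}.\label{limit}
\end{equation}
This representation also shows that $X$ is strictly decreasing.

If $1/a<2qX(u)/\pi$, then $gG_A\leq2$ for small $\ell$ and large $L$. Equation~(\ref{pair}) then yields $H\geq\Gamma(\epsilon-A)$, that is,
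\begin{equation}
H\geq\Gamma\big(\min(\epsilon,q^2)\big)-(1-u)q^2N
=uq^2N-\Gamma\big((q^2-\epsilon)_+\big),\label{op}
\end{equation}
where $(\cdot)_+$ is the positive part. Each momentum holds at most two atoms, so in the limit
\begin{equation}
\frac{\langle H\rangle}{L^3}\geq uq^2n-\frac{2q^5}{15\pi^2}.\label{lin}
\end{equation}
By approaching $u$ from below, we extend Eq.~(\ref{lin}) to $1/a=2qX(u)/\pi$.

We now choose $q=k_FY(u)^{-1/3}$. This is the value for which the distribution $\sqrt{n_k}=(1-u)q^2/A_k$, which is filled up to $k=q$, has density $n$. Dividing Eq.~(\ref{lin}) by $n\epsilon_F$, we arrive at our main result. For every $u<1$,
\begin{equation}
h(\xi)\geq\frac{u}{Y(u)^{2/3}}-\frac{2}{5\,Y(u)^{5/3}}
\qquad\text{at}\qquad
\xi=\frac{2X(u)}{\pi\,Y(u)^{1/3}} .\label{main}
\end{equation}
Here $\xi\to-\infty$ as $u\to1$, and $\xi\to(4/3\pi)^{1/3}\approx0.75$ as $u\to-\infty$. Every coupling between these values is therefore covered. At larger $\xi$ we use $h\geq-\xi^2$. We denote the best of these lower bounds at a given coupling by $h_-(\xi)$. Table~\ref{tab} lists some values.

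\begin{table}[h]
\begin{tabular}{l|cccccc}
\hline\hline
$u$ & $0.9$ & $0.8$ & $0.6$ & $u_0$ & $0$ & $-1$\\
$\xi$ & $-2.446$ & $-1.115$ & $-0.324$ & $0$ & $0.267$ & $0.501$\\
\hline
Eq.~(\ref{main}) & $0.502$ & $0.411$ & $0.254$ & $0.124$ & $-0.040$ & $-0.247$\\
Eq.~(\ref{goto}) & $0$ & $0$ & $0$ & $0$ & $-0.071$ & $-0.251$\\
\hline\hline
\end{tabular}
\caption{Lower bounds on $h(\xi)$, rounded to three decimals. The ideal gas has $h=0.6$.}\label{tab}
\end{table}

Unitarity corresponds to the zero $u_0$ of $X$, which solves
\[
\sum_{j=1}^\infty\frac{u_0^{\,j}}{2j-1}+\frac{1}{3(1-u_0)}=1 .
\]
At $u=0.388$ the two terms are $0.454542$ and $0.544662$, and their sum has slope $2.29$. Hence $u_0=0.38834\ldots$. The definitions~(\ref{XY}) imply $uY-1=-\frac32(1-u)^2X$, so $Y(u_0)=1/u_0$. Equation~(\ref{main}) then reads $h(0)\geq\frac35u_0^{5/3}$, or
\begin{equation}
1+\beta\geq u_0^{5/3}=0.2067\ldots\label{bertsch}
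\end{equation}

\subsection{Continuum formulation}

These lower bounds also hold for the continuum quadratic form used in Ref.~\cite{goto}. Write $H=H_0-gT^\dagger T$, where $T$ restricts a wave function to coincident pairs. Take $\Psi=\Phi+(H_0+\lambda)^{-1}T^\dagger\zeta$ with $\lambda>0$, where the regular part $\Phi$ and the charge $\zeta$ have smooth, compactly supported Fourier transforms. From $\|gT\Psi-\zeta\|^2\geq0$ we get
\[
\langle\Psi,(H+\lambda)\Psi\rangle\leq\langle\Phi,(H_0+\lambda)\Phi\rangle
+\big\langle\zeta,[g^{-1}-T(H_0+\lambda)^{-1}T^\dagger]\zeta\big\rangle .
\]
Proposition 3.1 of Ref.~\cite{goto} states that, on the infinite lattice, the last term converges to the continuum charge form as $\ell\to0$. The right side thus tends to the continuum form of $H+\lambda$. Also, $\Psi$ converges in momentum space by dominated convergence.

Such $(\Phi,\zeta)$ are dense in $H^1\times H^{1/2}$, where the form is continuous. Hence Eq.~(\ref{op}), whose right side is bounded at fixed $N$, holds for the continuum form. In a Dirichlet box the momentum density of each spin is at most $L^3/(2\pi)^3$~\cite{liyau}. Equations~(\ref{lin})--(\ref{bertsch}) follow for the thermodynamic limit constructed in Ref.~\cite{goto}.

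\section{III. The contact from two-sided energy bounds}

On the lattice, the contact of any state is~\cite{wc}
\[
C=\frac14\int dx\,\langle\Delta_x^\dagger\Delta_x\rangle,\qquad\Delta_x=gB_x .
\]
Factorizing this expectation value gives the mean field relation $c=m^2\Delta^2/\hbar^4$ of Ref.~\cite{dd}. We do not factorize it. The coupling $g$ is a convex function of $1/a$ with derivative $g^2/8\pi$. Hence, in any fixed state,
\begin{equation}
\langle H(a')\rangle\leq\langle H(a)\rangle-\frac{C}{2\pi}\Big(\frac1{a'}-\frac1a\Big).\label{chord}
\end{equation}
This contains the known concavity of the ground state energy in $1/a$~\cite{wc}. For the uniform gas it implies
\begin{equation}
h(\xi')\leq h(\xi)-\frac{3\pi}{2}s(\xi)\,(\xi'-\xi).\label{chord2}
\end{equation}

\subsection{Bounds at arbitrary coupling}

Mean field theory supplies an upper bound on the energy. A BCS state with occupations $n_k$ has energy density
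\[
2\int_k\epsilon_kn_k-g\Big(\int_k\sqrt{n_k(1-n_k)}\Big)^2-\frac{gn^2}{4}.
\]
The last term vanishes as $\ell\to0$, and the rest differs from Eq.~(\ref{func}) only by the factor $1-n_k$. Its minimum is the usual mean field equation of state $h_+(\xi)$. It is known that $h_+(0)=\frac35\times0.5906$ and that $h_+=-\xi^2+O(1/\xi)$ for $\xi\to\infty$~\cite{bcs,rev}.

Inserting $h_-\leq h\leq h_+$ into Eq.~(\ref{chord2}), we find
\begin{equation}
\sup_{\xi'<\xi}\frac{h_-(\xi')-h_+(\xi)}{\xi-\xi'}\;\leq\;\frac{3\pi}{2}s(\xi)\;\leq\;
\inf_{\xi'>\xi}\frac{h_+(\xi)-h_-(\xi')}{\xi'-\xi}.\label{window}
\end{equation}
A simpler consequence follows from Eq.~(\ref{chord2}) with $\xi'=3\pi s/4$ and $h(\xi')\geq-\xi'^2$:
\begin{equation}
\Big(\frac{3\pi s}{4}-\xi\Big)^2\leq h(\xi)+\xi^2 .\label{dimer}
\end{equation}
In the BEC limit this gives $s=(4\xi/3\pi)[1+O(\xi^{-3/2})]$.

At unitarity we use the point $u=0.9$ on the left of Eq.~(\ref{window}), and Eq.~(\ref{dimer}) for the upper bound. We obtain
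\begin{equation}
0.012\leq s(0)\leq0.253 .\label{sunit}
\end{equation}
The large momentum tail of the structure factor is proportional to $s$~\cite{dd}, so it inherits these bounds.

\subsection{The BCS limit}

We now show that, as $\xi\to-\infty$,
\begin{equation}
h(\xi)=\frac35+\frac{2}{3\pi\xi}+O(|\xi|^{-5/4}),\qquad
s(\xi)=\frac{4}{9\pi^2\xi^2}\big[1+O(|\xi|^{-1/8})\big].\label{weak}
\end{equation}
These leading terms are familiar from perturbation theory, and the first formula is an input of the interpolation used in Ref.~\cite{dd}. The second formula follows from the first by Eq.~(\ref{chord2}) with $\xi'=\xi(1\pm|\xi|^{-1/8})$.

For the lower bound on $h$, put $u=1-\tau$ in Eq.~(\ref{main}). As $\tau\to0$ we have $X=-1/(3\tau)+O(|\ln\tau|)$ and $Y=1+3\tau/2+O(\tau^2|\ln\tau|)$. Thus
\[
h\geq\frac35-\tau-O(\tau^2|\ln\tau|)=\frac35+\frac{2}{3\pi\xi}-O(\xi^{-2}\ln|\xi|).
\]

The BCS state cannot give the matching upper bound, because its Hartree term vanishes with $g$. Instead we bound the contact from below using the stationarity of the ground state, and then integrate over the coupling.

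We set $k_F=1$ and $\rho=n/2$, and fix a small $a<0$. The constants in $\lesssim$ and $O(\cdot)$ are absolute. The estimates hold once $\ell$ is small and $L$ is large, depending on $a$.

\emph{An auxiliary ground state.} Let $p(x)=(1+|x|)^{-4}$, with $|x|$ the periodic distance, so that $p(x)p(y)\leq p(x\pm y)$. With $\hat n(x)$ the total density operator, define
\[
Z_z=\int dx\,p(x-z)\hat n(x),\qquad H'=H(a')+a^2\int dz\,Z_z^2,\qquad a\leq a'<0 .
\]
The added term is positive and serves to suppress dense clusters of atoms.

Let $\langle\cdot\rangle$ be a ground state of $H'$. We may remove coherences between particle numbers and average over translations without changing its energy or contact. It is then a translation invariant mixture of eigenstates, so $\langle[O,H']\rangle=0$ for every operator $O$. We write
\[
\|O\|_*=\langle O^\dagger O\rangle^{1/2},\qquad \Delta_x=g(a')B_x,\qquad D=\|\Delta_0\|_*,\qquad M=1+\|Z_0\|_* .
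\]

For $0\leq u<1$ we have $-X(u)\leq4/[3(1-u)]$. Equation~(\ref{op}) therefore applies with $q=2$ and $u=1-2|a|$, and gives
\[
H(a')\geq H(a)\geq\Gamma(\min(\epsilon,4))-8|a|N .
\]
In the ideal Fermi gas $\langle Z_0^2\rangle\lesssim1$. Using that gas as a trial state, we see that $\langle H'\rangle/L^3$ exceeds the ideal gas energy density by at most $O(a^2)$. Let $P_k$ equal one for $\epsilon_k\leq1$ and zero otherwise. The two estimates combine to
\[
\sum_\sigma\int_k|\min(\epsilon_k,4)-1|\,|n_{k\sigma}-P_k|+a^2\langle Z_0^2\rangle\lesssim|a| .
\]
Treating the shell $|\epsilon_k-1|\leq|a|^{1/2}$ separately, we obtain
\begin{equation}
\nu\equiv\sum_\sigma\int_k|n_{k\sigma}-P_k|\lesssim|a|^{1/2},\qquad M\lesssim|a|^{-1/2}.\label{apriori}
\end{equation}

Suppose that $f$ has a Fourier transform bounded by $O(1)$. Then both $\|\psi_\sigma((1-P)f)\|_*$ and $\|\psi^\dagger_\sigma(Pf)\|_*$ are $O(\sqrt\nu)$. For four such functions it follows that
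\begin{align}
&\Big|\big\langle[\psi_\downarrow(v')\psi_\uparrow(v)]^\dagger\psi_\downarrow(f')\psi_\uparrow(f)\big\rangle-\langle f,Pv\rangle\langle f',Pv'\rangle\Big|\nonumber\\
&\qquad\lesssim\sqrt\nu\,(1+\|v\|+\|v'\|)(1+\|f\|+\|f'\|).\label{wick}
\end{align}
Indeed, replacing $f,f'$ by $Pf,Pf'$ changes $\psi_\downarrow(f')\psi_\uparrow(f)$ by at most $O(\sqrt\nu)(\|f\|+\|f'\|)$ in $\|\cdot\|_*$. The same holds for $v,v'$. The projected operators have norm $O(1)$, and moving the creation operators to the right leaves the stated contraction plus $O(\sqrt\nu)$.

\emph{The stationarity condition.} From here to the end of this section, let $f_t=e^{-t\epsilon}\delta_0$ with $0<t\leq1$. This lattice heat kernel is a probability density. It satisfies $\max f_t\lesssim t^{-3/2}$, $\int|x|^2f_t\leq6t$, and $\int p^{-2}f_t\lesssim1$. Consequently
\begin{equation}
\|f_t/p\|\lesssim t^{-3/4},\qquad\|f_t/p\|_1\lesssim1 .\label{heat}
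\end{equation}
We also use $\|\psi_\sigma(f)\|_*\leq\sqrt n\,\|f\|_1$, which follows from the triangle inequality.

Let $\varphi(x)=\int_k\theta(k)e^{ikx}$, where $\theta$ is a fixed smooth, real, even function of compact support, equal to one for $|k|\leq2$. Then $|\varphi|\lesssim p^2$ and $P\varphi=P\delta_0$. Define
\[
K=B(\varphi),\qquad R=\int_0^1B(f_t)\,dt .
\]
The operator $K$ has norm $O(1)$, and $\|R\|_*\lesssim\int_0^1t^{-3/4}dt\lesssim1$.

We have $[R,\Gamma(\epsilon)]=B_0-B(f_1)$. For real $f$, the commutator with the contact interaction $H_{\rm int}$ is
\begin{equation}
[B(f),H_{\rm int}]=-\int dy\,f(y)^2\Delta_y+\sum_\sigma\int dy\,f(y)\,\psi_\sigma^\dagger(y)\psi_\sigma(f)\Delta_y .\label{comm}
\end{equation}
With $w(y)=\int_0^1f_t(y)^2dt$, the condition $\langle[K^\dagger R,H']\rangle=0$ becomes
\begin{equation}
\langle K^\dagger B_0\rangle-\int dy\,w(y)\langle K^\dagger\Delta_y\rangle
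=\langle K^\dagger B(f_1)\rangle+\langle[K,\Gamma(\epsilon)]^\dagger R\rangle+I_1+I_2+I_3,\label{stat}
\end{equation}
where
\begin{align*}
I_1&=-\sum_\sigma\int_0^1dt\int dy\,f_t(y)\langle K^\dagger\psi_\sigma^\dagger(y)\psi_\sigma(f_t)\Delta_y\rangle,\\
I_2&=\langle[K,H_{\rm int}]^\dagger R\rangle,\qquad
I_3=-a^2\int dz\,\langle[K^\dagger R,Z_z^2]\rangle .
\end{align*}

\emph{The main terms.} Let $K_y$ be the translate of $K$ by $y$, so that $\langle K^\dagger\Delta_y\rangle=\langle K_{-y}^\dagger\Delta_0\rangle$. Since $\theta$ has compact support, $K_y+K_{-y}-2K$ has norm $O(|y|^2)$. The weight $w$ is even, and $\int|y|^2w\lesssim\int_0^1t^{-1/2}dt\lesssim1$. We may therefore replace $\Delta_y$ by $\Delta_0$ on the left of Eq.~(\ref{stat}), with error $O(D)$. The ultraviolet divergence then cancels:
\[
\frac{1}{g(a')}-\int dy\,w(y)=\frac{1}{g(a')}-\int_k\frac{1-e^{-2\epsilon_k}}{2\epsilon_k}=\frac{1}{8\pi|a'|}+O(1).
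\]
The left side of Eq.~(\ref{stat}) is thus $\langle K^\dagger\Delta_0\rangle/(8\pi|a'|)+O(D)$.

On the right side we use Eqs.~(\ref{wick}) and (\ref{heat}). Put $r(t)=\int_kP_ke^{-t\epsilon_k}$. Up to $O(\sqrt\nu)$, the first two terms equal
\[
r(1)^2-2\int_0^1r(t)r'(t)\,dt=r(0)^2,
\]
and $r(0)\to\rho$ in the zero-range limit. Equation~(\ref{wick}) also gives $\|K\|_*=r(0)+O(\sqrt\nu)$.

\emph{The error terms.} We have $\|\psi_\sigma(y)K\|_*=\|K\psi_\sigma(y)\|_*\lesssim1$ and $\|\psi_\sigma(f_t)\Delta_y\|_*\leq\|f_t\|D$. Hence $|I_1|\lesssim D$.

For $I_2$, Eq.~(\ref{comm}) and the Cauchy-Schwarz and Minkowski inequalities give
\begin{align*}
|I_2|&\lesssim D\|R\|_*+D\Big(\sum_\sigma\int dy\,p(y)\|\psi_\sigma(y)R\|_*^2\Big)^{1/2}\\
&\lesssim D+D\int_0^1dt\,\|f_t\|\,\langle\psi_\uparrow^\dagger(f_t)Z_0\psi_\uparrow(f_t)\rangle^{1/2}.
\end{align*}
Because $f_t$ is a probability density, the last expectation value is at most $\int dx\,f_t(x)\langle\hat n(x)Z_0\rangle$. The density operators commute and obey $p(x)Z_x\leq Z_0\leq Z_x/p(x)$. By translation invariance,
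\[
\langle\hat n(x)Z_0\rangle\leq\frac{\langle\hat n(0)Z_0\rangle}{p(x)},\qquad
\langle Z_0^2\rangle\geq\langle\hat n(0)Z_0\rangle\int dx\,p(x)^2 .
\]
Together with Eq.~(\ref{heat}), these give $|I_2|\lesssim DM$.

For $I_3$, we use $[O,Z_z^2]=2Z_z[O,Z_z]+[[O,Z_z],Z_z]$ with $O=K^\dagger R$. Each commutation multiplies one of the four orbitals in $O$ by $\pm p(x-z)$, and $p(x-z)\leq\min[1,p(z)/p(x)]$. In each resulting product, we let the rightmost annihilator act on the state and bound the other three operators in norm. By Eq.~(\ref{heat}), both the single and the double commutator are $O(p(z))$ in $\|\cdot\|_*$. Hence $|I_3|\lesssim a^2M$.

\emph{Integration over the coupling.} Collecting these estimates and using Eq.~(\ref{apriori}), we find
\[
\frac{\langle K^\dagger\Delta_0\rangle}{8\pi|a'|}=\rho^2+O(|a|^{1/4})+O(D|a|^{-1/2}).
\]
Since $|\langle K^\dagger\Delta_0\rangle|\leq\|K\|_*D$ and $|a'|\leq|a|$, it follows that
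\[
D\geq8\pi|a'|\rho\,\big[1-O(|a|^{1/4})\big],
\]
uniformly for $a\leq a'<0$.

The ground state energy density $e'$ of $H'$ is a concave Lipschitz function of $g(a')$. By the Hellmann-Feynman theorem, $de'/d|a'|=-D^2/(8\pi a'^2)$ almost everywhere. We integrate from $a'=0^-$, where $e'\leq\frac35n+O(a^2)$, to $a'=a$, where $H\leq H'$. This gives
\[
nh\leq\frac35n-8\pi|a|\rho^2+O(|a|^{5/4}).
\]
As $8\pi\rho^2/n=2/(3\pi)$, the proof of Eq.~(\ref{weak}) is complete.

\section{IV. Harmonically trapped Fermions}

We now place $N$ atoms on the infinite lattice in the potential $V(x)=\frac14\sum_i\omega_i^2x_i^2$, and write $\bar\omega=(\omega_1\omega_2\omega_3)^{1/3}$. We use neither the local density approximation nor a polytropic equation of state.

\subsection{Energy at unitarity}

We adapt the coherent state argument used for Thomas-Fermi theory in Ref.~\cite{lieb81}. Let $\chi$ be the Gaussian ground state of the trap, normalized on the lattice, and let $\chi_z(x)=\chi(x-z)$. Fix $0<u<u_0$ and $\mu_0>0$. For each site $z$, put
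\[
\mu(z)=(\mu_0-V(z))_+,\qquad q_z^2=\mu(z)/u,\qquad A_z=\epsilon-\mu(z)+(q_z^2-\epsilon)_+ .
\]

At unitarity, $gG_{A_z}$ depends only on $u$ and $q_z\ell$. Since $X(u)>0$ and $q_z$ is bounded, Eq.~(\ref{limit}) shows that $gG_{A_z}\leq2$ for all $z$ once $\ell$ is small. Where $q_z=0$, we use $A_z=\epsilon+\eta$ and let $\eta\to0^+$. Summing Eq.~(\ref{pairloc}) over $z$ gives
\[
H\geq\Gamma\Big(\epsilon-\int dz\,\chi_zA_z\chi_z\Big).
\]

The three parts of $A_z$ are estimated by
\begin{align*}
\int dz\,\chi_z\epsilon\chi_z&\leq\epsilon+\langle\chi,\epsilon\chi\rangle,\\
\int dz\,\mu(z)\chi_z(x)^2&\geq\mu_0-V(x)-\langle\chi,V\chi\rangle,\\
\Gamma\big(\chi_z(q_z^2-\epsilon)_+\chi_z\big)&\leq2\int_{\rm BZ}\frac{d^3k}{(2\pi)^3}(q_z^2-\epsilon_k)_+ .
\end{align*}
The first line follows from $\epsilon_{k+k'}+\epsilon_{k-k'}\leq2\epsilon_k+2\epsilon_{k'}$. The second holds because $V$ is quadratic and $\chi$ is even. The third is the Pauli principle, which bounds a positive one-body operator by its trace for each spin.

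As $\ell\to0$, the total ground state energy $E_T$ therefore satisfies
\[
E_T\geq N\mu_0-\frac N2\sum_i\omega_i-\int d^3z\,\frac{2q_z^5}{15\pi^2}
=N\mu_0-\frac N2\sum_i\omega_i-\frac{\mu_0^4}{12\,u^{5/2}\bar\omega^3}.
\]
We choose $\mu_0=u^{5/6}(3N)^{1/3}\bar\omega$ and let $u\to u_0$. For every $N$,
\begin{equation}
E_T\geq u_0^{5/6}\,\frac{(3N)^{4/3}}{4}\,\hbar\bar\omega-\frac N2\sum_i\hbar\omega_i,\qquad u_0^{5/6}=0.454\ldots\label{trap}
\end{equation}
Thus the trapped unitary gas keeps the $N^{4/3}$ growth of the ideal gas energy. The same bound holds for all $a<0$, where the attraction is weaker.

\subsection{Contact in a trapped system}

Let $\kappa=C/(4\pi N)$, and let $E_V$ be the trapping energy. In Eq.~(\ref{chord}) we take $1/a'=\kappa$ and use the stability bound $H(a')\geq-N/a'^2$. This gives $\langle H\rangle/N\geq\kappa^2-2\kappa/a$.

In a stationary state, Tan's virial theorem reads $\langle H\rangle=E_V-C/(4\pi a)$~\cite{tan}. Hence $\kappa^2-\kappa/a\leq E_V/N$. Restoring units,
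\begin{equation}
C\leq2\pi N\Big[\frac1a+\sqrt{\frac1{a^2}+\frac{8mE_V}{\hbar^2N}}\,\Big].\label{ctrap}
\end{equation}
The size of the cloud therefore limits the contact at any temperature and any $N$.

\section{V. Collective oscillations}

Consider the zero-range gas in a spherical trap of frequency $\omega_0$. We stay away from crossings of the ground level, so that second order perturbation theory applies. Let $\omega_M$ be the lowest frequency excited by $Q=\sum_ir_i^2$. The energy weighted and compressibility sum rules give~\cite{menotti,dd}
\[
\omega_M^2\leq\frac{m_1}{m_{-1}}=4\omega_0^2\Big(-\frac{\partial\ln\langle Q\rangle}{\partial\ln\omega_0}\Big)^{-1}.
\]
Reference~\cite{dd} evaluates this derivative for a polytrope. It can instead be bounded exactly.

By dimensional analysis, $E_T=\omega_0F(y)$ with $y=1/(a\sqrt{\omega_0})$. Equation~(\ref{chord}) shows that $F''\leq0$ and that $\omega_0yF'=-C/(2\pi a)$. The Hellmann-Feynman theorem gives
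\[
E_V=\frac{\omega_0^2}{4}\langle Q\rangle=\frac{\omega_0}{2}\Big(F-\frac{yF'}{2}\Big).
\]
Differentiating once more,
\[
-\frac{\partial\ln\langle Q\rangle}{\partial\ln\omega_0}
=1+\frac{\omega_0(yF'-y^2F'')}{8E_V}\geq1-\frac{C}{16\pi aE_V}.
\]
Whenever the right side is positive, we obtain, in ordinary units,
\begin{equation}
\omega_M\leq2\omega_0\Big(1-\frac{\hbar^2C}{32\pi maE_V}\Big)^{-1/2}.\label{mono}
\end{equation}

For $a<0$ and $C>0$, there is thus a monopole excitation strictly below $2\omega_0$, at any particle number. The first order frequency shift near unitarity was related to the contact in Refs.~\cite{listr,wc}. Equation~(\ref{mono}) requires no expansion in $1/a$, and the term dropped in deriving it is of second order in $1/a$.

\section{VI. Summary}

We derived an operator inequality for the pair density and turned it into an explicit lower bound on the equation of state in the BCS-BEC crossover. At unitarity it raises the rigorous lower bound on the Bertsch parameter from $0$ to $0.2067$. In the BCS limit we proved a matching upper bound, which fixes the first order energy and the leading contact of the zero-range gas. We also bounded the contact at all couplings, and the energy, contact, and monopole frequency in a trap.

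These bounds do not replace numerical work near unitarity. The accepted value $1+\beta\approx0.37$ lies well above our bound, and the interval in Eq.~(\ref{sunit}) is wide. For $\xi$ above about $0.75$ our lower bound coincides with that of Ref.~\cite{goto} and misses the repulsion between molecules. The argument also requires equal masses.

\end{document}
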